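# The optimal base for every list constraint problem on bounded treewidth, and a counterexample to the Larose–Tardif conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every finite valued constraint language with lists, we determine the optimal base of the exponent in the running time parameterized by treewidth. Hard and soft constraints of any fixed arity are allowed. The base is an integer: the largest size of a set on which all fractional polymorphisms act as projections. The algorithm is unconditional, and the lower bound assumes pw-SETH.

Without lists, we show that the textbook algorithm for $H$-coloring can be beaten whenever $H$ is not a projective core. We construct a connected non-bipartite core that is indecomposable but not projective, refuting a conjecture on which the known classification rests. We also determine the optimal base of vertex deletion to $H$-colorability for every $H$.

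## 1. Introduction

Fix a finite set $D$ and a finite set $\Gamma$ of cost functions $\varphi:D^r\to\mathbb Q\cup\{\infty\}$. An instance of $\mathrm{LVCSP}(\Gamma)$ has $n$ variables, a list $L(v)\subseteq D$ for each variable $v$, and an objective
$$\Phi(x)=\sum_C w_C\,\varphi_C(x).$$
Each constraint $C$ applies a member of $\Gamma$ to a tuple of variables, its scope, and has a positive rational weight $w_C$. An assignment is *feasible* if it respects the lists and has finite cost. The task is to find a cheapest feasible assignment, if one exists.

The input includes a tree decomposition of width $t$ in which every scope lies in some bag. Dynamic programming takes time $O^*(|D|^t)$, where $O^*$ hides a polynomial in the input size whose degree may depend on $\Gamma$. We ask for the best possible base.

### Previous results

- Lokshtanov, Marx and Saurabh [12] showed that the optimal base for $q$-Coloring, $q\ge3$, is $q$.
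- The optimal base for list homomorphism to an undirected graph was determined in [5, 14].
- Esmer, Focke, Marx and Rzążewski [6] determined it for the vertex- and edge-deletion versions. They left the versions without lists open.
- Greilhuber, Marx, Osipov, Piecyk, Rzążewski and Živný [7] recently determined it for $\mathrm{LVCSP}(\Gamma)$ whenever $\Gamma$ is **finite-valued**.
- Without lists, Okrasa and Rzążewski [15] showed that the base for $\mathrm{Hom}(H)$ is $|V(H)|$ when $H$ is a projective core with at least three vertices. Their classification of all $H$ assumes two conjectures. The first, originating in a problem of Larose and Tardif [11], says that every indecomposable connected non-bipartite core is projective.

The theorem of [7] allows no hard constraints other than lists. It therefore does not cover conservative CSPs, list homomorphism to digraphs, or minimum-cost homomorphism. Replacing hard constraints by penalties changes the answer, as 2-SAT and Max-2-SAT show.

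Refutations of ETH and fixed-width SETH have recently been announced (see [7]). Like [7], we use **pw-SETH** [10]: for no $\varepsilon>0$ can 3-SAT be solved in time $O^*((2-\varepsilon)^t)$ given a path decomposition of width $t$. This follows from the corresponding hypothesis for $n$-variable CNF-SAT with unbounded clause length. It implies that $q$-Coloring, for $q\ge3$, has no $O^*((q-\varepsilon)^t)$ algorithm on path decompositions [10].

### New results

An operation $f:D^k\to D$ is *conservative* if it always returns one of its arguments. Operations act on tuples coordinatewise. A *fractional polymorphism* is a probability distribution on conservative $k$-ary operations such that
$$\mathbb E_f\,\varphi(f(x^1,\dots,x^k))\le \frac1k\sum_i\varphi(x^i)\tag{1}$$
for all $\varphi\in\Gamma$ and all tuples $x^i$ of finite cost.

Let $\mathcal C$ be the set of operations having positive probability in some fractional polymorphism. Call $S\subseteq D$ *free* if every member of $\mathcal C$ restricts to a projection on $S$. Let $q(\Gamma)$ be the largest size of a free set.

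**Theorem 1.** Let $\Gamma$ be any finite valued constraint language, and let $q=q(\Gamma)$.

(a) $\mathrm{LVCSP}(\Gamma)$ can be solved deterministically in time $O^*(q^t)$.

(b) If $q\ge2$, then for no $\varepsilon>0$ can it be solved in time $O^*((q-\varepsilon)^t)$, even on path decompositions, unless pw-SETH fails.

A graph $H$ is a *core* if all its endomorphisms are automorphisms. It is *projective* if every idempotent homomorphism $H^k\to H$ is a projection. It is *indecomposable* if it is not a direct product of two graphs, loops allowed, with at least two vertices each.

**Theorem 2.**

(a) If $H$ has $h\ge3$ vertices and is not a projective core, then $\mathrm{Hom}(H)$ can be solved in time $O^*((h-1)^t)$.

(b) There is a connected non-bipartite core that is indecomposable and not projective.

Both parts are unconditional. Part (a) is the converse of the lower bound in [15]. Part (b) refutes Conjecture 1 of [15], and by (a) the base predicted there is not optimal for this graph.

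The problem $\mathrm{HomVD}(H)$ asks for the fewest vertex deletions after which the input graph has a homomorphism to $H$. It is trivial if $H$ has a loop. The next theorem answers the treewidth form of the first open problem in [6].

**Theorem 3.** Let $H$ be loopless with an $h$-vertex core. Then $\mathrm{HomVD}(H)$ can be solved in time $O^*((h+1)^t)$. For no $\varepsilon>0$ can it be solved in time $O^*((h+1-\varepsilon)^t)$, unless pw-SETH fails.

We do not determine the exact base for every language without lists. In particular, it remains open for general $\mathrm{Hom}(H)$ and its edge-deletion version.

## 2. Tools and plan

We use the following known results.

**(T1)** The set $\mathcal C$ contains the projections and is closed under composition [9]. Its members preserve feasibility. Write $\mathcal C_k$ for its $k$-ary part. By averaging, there is a fractional polymorphism $\omega_k$ with support $\mathcal C_k$ that is invariant under permuting arguments.

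**(T2)** If $q(\Gamma)=1$, then $\mathrm{LVCSP}(\Gamma)$ is solvable in polynomial time. This is the tractable side of the conservative valued dichotomy [2, 8, 9]. The usual criterion is that no subalgebra of $(D,\mathcal C)$ has a two-element quotient on which all operations are projections. By conservativity, representatives of the two classes would form a free pair.

**(T3)** If $L$ is not free and $|L|\ge3$, then some member of $\mathcal C$ restricts on $L$ to a binary non-projection, a majority operation, or a semiprojection. A semiprojection is a non-projection of arity at least three that returns its first argument whenever two arguments are equal. This is Rosenberg's theorem [16]. Its other two types, non-identity unary maps and $x+y+z$ in a Boolean group, are not conservative on $L$.

**(T4)** A submodular function on a family closed under union and intersection can be minimized in polynomial time with a value oracle. One needs the smallest and largest members of the family, and the smallest member containing each element [17].

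By (T3), arities up to $\max(3,|D|)$ determine which sets of size at least three are free. Rosenberg's theorem gives the same for pairs. Hence $q(\Gamma)$ is computable by linear programming.

By (T2), we may assume $q\ge2$. For an instance $I$, let $\mathcal L(I)$ be the family of all subsets of its lists. If every list has size at most $q$, we use dynamic programming. Otherwise, fix a largest list $L$. It is not free, and $|L|\ge3$.

Variables with list $L$ are *big*. A *box* is a product of sublists. It is *small* if it gives every big variable a proper subset of $L$. Restricting to a small box removes $L$ from $\mathcal L(I)$, so recursion on small boxes has depth at most $2^{|D|}$.

It therefore suffices to solve $I$ with polynomially many such recursive calls. We may also delete a value from a list and restart, provided that this preserves the optimum. There are at most $|D|n$ restarts.

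## 3. Feasibility

Let $r\ge2$ bound the arities in $\Gamma$.

**Theorem 4.** Consider list instances whose constraints are relations of arity at most $r$ preserved by $\mathcal C$. In time $O^*(q^t)$ we can find a solution or report that none exists.

We cut the instance apart and reassemble it one equality at a time. Stored solutions of the current instance let us move any unknown solution into a small box. This is related to the witness sets of Bulatov and Dalmau [3] and the retractions of Maróti [13].

### 3.1 Reassembly

Replace each occurrence of a big variable in a constraint by a fresh copy with list $L$. Keep the original variables, and call the resulting instance $J_0$. Obtain $J_{j+1}$ from $J_j$ by adding one equality $x=x'$ between a copy and its original. The last instance is equivalent to $I$.

All these instances have width at most $\max(t,2r)$: for each constraint, attach a leaf bag containing its original scope and its copies.

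In $J_0$, each big variable occurs at most once. We can therefore solve $J_0$ inside any box with one recursive call, after projecting the big variables out of their constraints. The projected relations are still preserved by $\mathcal C$.

Every solution of $I$ gives a solution of every $J_j$. Thus, whenever a value turns out to be impossible for a big variable in some $J_j$, we may delete it from the original variable and restart.

A *pin* prescribes a value for one big variable. We show how to pass from $J=J_j$ to $J'=J_{j+1}$ in each case of (T3). A conservative binary operation acts on each pair as a projection or a semilattice operation, so the following three cases are exhaustive.

### 3.2 A majority operation or a semiprojection

Such an operation $f$ returns its first argument whenever that argument equals the second or the third. Moreover, some map $f(\cdot,b_2,\dots,b_k)$ is not surjective on $L$. For majority, take $b_2=b_3$. For a semiprojection, take distinct $b_1,\dots,b_k$ with $f(b_1,\dots,b_k)\ne b_1$; then $b_1$ is not in the image.

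For every set of at most four pins, we store a solution of $J$ satisfying them, or the information that none exists. To obtain this table for $J'$, it suffices to solve $J$ under any set $\pi$ of at most six pins. Split $\pi$ into sets $\pi_1,\pi_2$ of size at most three.

For each big variable $w$, look up solutions $y^2,\dots,y^k$ with $y^i_w=b_i$, such that $y^2$ satisfies $\pi_1$ and $y^3$ satisfies $\pi_2$.

- If some $y^i$ does not exist, then every solution satisfying $\pi$ avoids $b_i$ at $w$.
- Otherwise, $s\mapsto f(s,y^2,\dots,y^k)$ maps solutions satisfying $\pi$ to solutions satisfying $\pi$. It acts coordinatewise and is not surjective at $w$.

Compose all the maps from the second alternative. The composition moves every solution satisfying $\pi$ into a known small box, while preserving $\pi$. One recursive call finishes the query.

### 3.3 A binary non-projection that is a projection on each pair

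Let $e$ be this operation. Call a pair *swapped* if $e$ is the second projection on it. Both swapped and unswapped pairs occur. After transposing $e$ if necessary, no element forms a swapped pair with every other element. Hence $e(c,L)\ne L$ for all $c\in L$.

Fix an element $b$ of a swapped pair, so that $e(\cdot,b)$ is not injective. For each big variable, store a solution of $J$ giving it the value $b$. Enumerate these solutions as $y^1,\dots,y^N$. It suffices to solve $J$ under a given set $\pi$ of pins.

Suppose a solution $s$ satisfies $\pi$, and put
$$u^0=s,\qquad u^i=e(u^{i-1},y^i),\qquad z^i=e(y^i,u^{i-1}).$$
Each of the solutions $u^N,z^1,\dots,z^N$ lies in a known small box. Their values at the pinned variables are determined by $\pi$.

Search for solutions $\tilde u^N,\tilde z^1,\dots,\tilde z^N$ in these boxes with these values. If a search fails, then $s$ does not exist. Otherwise, define $\tilde u^{i-1}=e(\tilde u^i,\tilde z^i)$. The identity $e(e(u,y),e(y,u))=u$ holds on $L$, so the solution $\tilde u^0$ satisfies $\pi$.

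### 3.4 A binary operation with a semilattice pair

Let $e$ be this operation, and put $a\cdot b=e(a,e(b,a))$. For distinct $a,b\in L$, write $a\to b$ if $a\cdot b=b$. This defines a digraph with at least one arc and no 2-cycles. If $a\not\to b$, then $a\cdot b=a$.

We need a lemma in the style of Bulatov's rectangularity lemmas [2].

**Lemma 5.** Let $K\subseteq L$ be strongly connected. Let $R\subseteq K^2$ be closed under multiplication and project onto $K$ in both coordinates. Then every element of $R$ can be reached from every other by right multiplications by elements of $R$.

*Proof.* Let $N(u)=\{v:(u,v)\in R\}$ be the row of $u$. If $(u,v),(u',v')\in R$ and $u\to u'$, multiplication shows that
$$v\to v'\quad\text{or}\quad v\in N(u').\tag{2}$$
The same holds with the coordinates exchanged.

(i) *If some row or column is full, then $R=K^2$.* Suppose $N(u)=K$ and $u\to u'$. By (2), every vertex outside $N(u')$ has arcs to all of $N(u')$. Thus no arc leaves $N(u')$, and $N(u')=K$. Strong connectivity proves the claim.

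(ii) *If every two rows meet, then $R=K^2$.* Choose a minimal $Y\subseteq K$ in which every two rows, not necessarily distinct, meet. For $u_0\in K$, consider
$$\{(u,u'):N(u)\cap N(u')\cap N(u_0)\cap Y\ne\emptyset\}.$$
This relation is symmetric, closed under multiplication, and has a full row. By (i), it equals $K^2$. Minimality gives $Y\subseteq N(u_0)$. Since $u_0$ was arbitrary, $R$ has a full column, and (i) applies.

Suppose that $R$ is connected as a bipartite graph. Repeatedly replace it by the relation "the two rows meet". This eventually gives $K^2$, and applying (ii) backwards gives $R=K^2$. We can then move the two coordinates separately.

Suppose instead that $R$ is disconnected. For $(u,v)$ and $(u',v')$ in different components, (2) shows that $u\to u'$ if and only if $v\to v'$. Consequently, whether these arcs exist depends only on the two components. The resulting digraph on components is strongly connected. Along each of its arcs, $(u,v)\cdot(u',v')=(u',v')$. The lemma follows. ∎

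A *sink* is a strong component of $L$ with no outgoing arc. Let $B$ be the union of the sinks. Let $A$ consist of the elements outside $B$ with no arc into $B$.

For each big $w$ and each $b\in B$, we store a *witness*: a solution with value $b$ at $w$ and values in $B$ at all big variables.

**Steps.** An element with arcs to all other elements is a *bottom*. It has no incoming arc and is not in $B$. Call a solution $y$ *proper* if no big variable takes a bottom value. For proper $y$, the box $N^+[y]$ given by the closed out-neighborhoods of its big coordinates is small. It contains $y\cdot s$ for every solution $s$, and all solutions in it are proper.

Given an arc $y_w\to c$, search $N^+[y]$ for a solution with value $c$ at $w$. If there is none, then $c$ is impossible at $w$, and we restart. Call this a *step*. Steps never move a coordinate out of a sink.

Thus, starting from a proper solution with $y_w$ in a sink $K$, polynomially many steps produce witnesses for all $(w,b)$ with $b\in K$. In $J_0$ we can search arbitrary boxes, so properness is unnecessary and the witnesses can be initialized.

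**Queries.** Let $J'$ add the equality $x=x'$. Given $a\in A\cup B$, a big variable $w$, and a sink $K$, we find a proper solution of $J$ with
$$s_x=s_{x'}=a,\qquad s_w\in K,$$
or decide that no solution has these properties.

Let $K(a)=\{a\}$ if $a\in A$, and otherwise let $K(a)$ be the sink of $a$. Let $\Sigma$ be the set of solutions of $J$ with $s_x,s_{x'}\in K(a)$ and $s_w\in K$.

Multiplying on the right by all witnesses in turn preserves $\Sigma$. This map is non-injective at every big variable, because some element of $B$ has an incoming arc. Its image contains no bottom value. Hence one recursive call finds a proper member of $\Sigma$, if $\Sigma$ is nonempty. For $a\in A$, this answers the query.

For $a\in B$, let $R$ be the projection of $\Sigma$ to $(x,x')$. It is closed under multiplication. Multiplying by witnesses shows that it projects onto $K(a)$ in both coordinates. For each pair of $R$ found so far, keep one proper representative $y\in\Sigma$, and search $N^+[y]$ for every other pair. By Lemma 5, this finds all of $R$, and so answers the query.

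**Updating the witnesses.** First find, for every $b\in B$, a solution of $J'$ with value $b$ at $x$. If one is missing, restart.

Suppose $J'$ has a solution $s$ with $s_w\in K$. Then it has one that also satisfies $s_x\in A\cup B$. Indeed, if $s_x\notin A\cup B$, then $s_x\to b$ for some $b\in B$, and we multiply $s$ by the solution just found for $b$.

The queries therefore either give a proper solution of $J'$ with $s_w\in K$, or show that all values in $K$ are impossible at $w$. Steps in $J'$ then produce the new witnesses. This proves Theorem 4. ∎

## 4. Optimization

We now prove Theorem 1(a). Use Theorem 4 to test feasibility and to delete all values that occur in no feasible assignment. Define
$$m_v(a)=\min\{\Phi(x):x\text{ feasible},\ x_v=a\}.$$
We do not know these finite numbers. However, applying (1) to minimizers shows that $m_v$ satisfies (1) on $L(v)$. We may delete $a$ from $L(v)$ whenever $m_v(a)$ is at least a convex combination of the values $m_v(b)$ with $b\ne a$.

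### 4.1 Binary operations

Draw $f$ from $\omega_2$. If distinct $a,b\in L(v)$ satisfy $\Pr[f(a,b)=b]>1/2$, then (1) gives $m_v(b)\le m_v(a)$, and we delete $a$. We may therefore assume
$$\Pr[f(a,b)=a]=\tfrac12\quad\text{for all distinct }a,b\text{ in a common list}.\tag{3}$$
Put
$$\alpha=\max_{b\in L}\ \Pr[f(a,b)=a\text{ for all }a\in L]\le\tfrac12 .$$

**Case $\alpha<1/2$.** Let $y$ be feasible, let $s$ be optimal, and put $\gamma=\Phi(y)-\Phi(s)$. Let $p$ be the composition of $T$ independent random maps $f(\cdot,y)$. By (1),
$$\mathbb E[\Phi(y)-\Phi(p(s))]\ge2^{-T}\gamma .$$
A conservative map $f(\cdot,b)$ is either the identity or non-injective. Thus the image of $p$ fails to be a small box with probability at most $n\alpha^T$.

Choose $T=O(\log n)$ with $n\alpha^T\le2^{-T-1}$. No outcome improves on $y$ by more than $\gamma$. Hence some outcome whose image is small improves on $y$ by at least $2^{-T-1}\gamma$.

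There are polynomially many outcomes. Optimize over all their small images, and replace $y$ by the best result if it is cheaper. Each round closes an inverse-polynomial fraction of the gap. After clearing denominators, the gap is an integer of polynomial bit length. The process therefore stops at an optimum after polynomially many rounds.

**Case $\alpha=1/2$.** Let $b$ attain the maximum. By (3), the events $f(a,b)=a$, for $a\in L\setminus\{b\}$, all coincide. By symmetry, so do the events $f(b,a)=a$. Thus every $f\in\mathcal C_2$ induces an operation $\bar f$ on the two blocks $\{b\}$ and $L\setminus\{b\}$.

The two projections are equally likely. By (3), the two semilattice operations also have a common probability $\beta$.

Suppose $\beta>0$. For a set $U$ of big variables, let $\psi(U)$ be the optimum when exactly the big variables in $U$ take the value $b$. One recursive call evaluates it. Inequality (1) gives
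$$\beta\bigl(\psi(U\cap U')+\psi(U\cup U')\bigr)\le\beta\bigl(\psi(U)+\psi(U')\bigr).$$
Theorem 4 supplies the required description of the family on which $\psi$ is finite, and (T4) solves the instance.

Suppose $\beta=0$. Let $\nu$ be $\omega_2$ conditioned on $\bar f$ being the first projection. Then
$$\mathbb E_{f\sim\nu}[\Phi(f(s,y))+\Phi(f(y,s))]\le\Phi(s)+\Phi(y).\tag{4}$$
Assume that some operation in the support of $\nu$ differs from the first projection on some list $L(v)$. Join distinct $a,a'\in L(v)$ if $\Pr_\nu[f(a,a')=a']>0$. By (3), this relation is symmetric. Let $M$ be a connected component with at least two elements.

Find a feasible assignment whose value at $v$ lies in $M$. Let $y$ be optimal subject to $y_v\in M$ and to every big variable staying in its block. For an optimal $s$, each $f(y,s)$ obeys these restrictions and so costs at least $\Phi(y)$. By (4), each $f(s,y)$ is optimal.

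Choose a neighbor $a$ of $y_v$ and an $f$ in the support with $f(a,y_v)=y_v$. Then $f(s,y)_v\ne a$, so we delete $a$.

We have now solved the instance or deleted a value, unless **each member of $\mathcal C_2$ acts as a single projection on all lists**.

### 4.2 Reduction to semiprojections

By identifying arguments, we see that each $f\in\mathcal C$ now acts in the same way on all two-element subsets of lists.

Suppose that for some $f$ this action is not a projection. Replace $D$ by the disjoint union of the distinct lists, tagging each value with its list. Restrict each argument of each cost function to the appropriate tag. Fractional polymorphisms lift to this language, and may be defined in any conservative way on arguments with mixed tags. The new language has no free pair. Only finitely many such languages can arise, so (T2) solves the instance.

Otherwise, each $f$ has an index $\xi(f)$ such that it returns argument number $\xi(f)$ on all two-element subsets of lists. Since $L$ is not free, there is a least $k$ for which some $f\in\mathcal C_k$ differs from this projection on some list. We have $k\ge3$. By minimality, every $f\in\mathcal C_k$ returns argument number $\xi(f)$ whenever its arguments lie in a list and two of them are equal.

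Let $\nu$ be $\omega_k$ conditioned on $\xi(f)=1$. From now on, $f$ ranges over its support. Choose a variable $v$ and a $k$-element set $X\subseteq L(v)$ on which some such $f$ is not the first projection.

A *transversal* is a family $\bar y=(y^a)_{a\in X}$ of feasible assignments with $y^a_v=a$. Let $f_a(\bar y)$ be the result of applying $f$ with $y^a$ first and the other members in a fixed order. We will use two properties.

**(R)** At every variable where two members of $\bar y$ agree, $f_a(\bar y)$ agrees with $y^a$.

**(I)** For every constraint $C$, and hence also for $\Phi$,
$$\sum_{a\in X}\mathbb E_{f\sim\nu}\,\varphi_C(f_a(\bar y))\le\sum_{a\in X}\varphi_C(y^a).$$

Property (I) is (1), rewritten using the symmetry of $\omega_k$.

Define the stochastic matrix $P(a,b)=\Pr_\nu[f_a(\bar y)_v=b]$, which does not depend on $\bar y$. A *move* $a\Rightarrow b$ is a pair $a\ne b$ with $P(a,b)>0$. At least one move exists. Put
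$$\delta(b)=1-\sum_aP(a,b),$$
so that $\sum_b\delta(b)=0$. Call $b$ a *source* if $\delta(b)>0$.

Applying (I) to minimizers gives $\sum_a\delta(a)m_v(a)\ge0$. If there is exactly one source, we can therefore delete it. Two cases remain.

### 4.3 No source

Here $P$ is doubly stochastic. The connected components of the move digraph are consequently strongly connected; call them *classes*.

Maintain a set $F$ of variables and, for each $a\in X$, a nonempty set $Y_a$ of feasible assignments with value $a$ at $v$. We require:

1. All assignments belonging to one class agree on $F$.
2. At each variable of $F$, the assignments take at most $k-2$ values in total.

Start with $F=\emptyset$ and any transversal. Let $B_a$ be the smallest box containing $Y_a$.

**If some $B_a$ is not small,** it contains all of $L$ at a big variable $w\notin F$. If there is a move $a\Rightarrow d$, choose one and take $c\notin\{a,d\}$. Otherwise choose any move $c\Rightarrow d$, which necessarily avoids $a$.

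Select a transversal from the stored sets with $y^a_w=y^c_w$. Replace $y^d$ by an output $f_a(\bar y)$ or $f_c(\bar y)$ realizing the chosen move. By (R), the values on $F$ are unchanged, and three members now agree at $w$.

In each class, make further replacements of this kind along a spanning out-tree of moves. They copy the root's values on $F\cup\{w\}$ to the whole class and introduce no new values there. Add $w$ to $F$, and reset the stored sets to the members of this transversal.

**If every $B_a$ is small,** let $y^a$ be optimal in $B_a$. For distinct $a,c\in X$ and each $f$, consider all outputs $f_a(\bar y)$ obtained when $y^c$ is replaced by an arbitrary list-respecting assignment with value $c$ at $v$.

These outputs form a box. At a big variable, either the $k-1$ fixed members contain a repeat, or their $k-1\ge2$ distinct values all give the same output by (R). Hence the box is small. It agrees with $y^a$ on $F$, and it has a single value $b$ at $v$, in the class of $a$.

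Optimize over this box. If the result is cheaper than $y^b$, it lies outside $B_b$. Add it to $Y_b$ and repeat.

The set $F$ grows at most $n$ times. Between these events, the boxes grow at most $k|D|n$ times. We therefore reach a transversal for which no such improvement exists.

Put $u(a)=\Phi(y^a)$. Apply (I) with $y^c$ replaced by a minimizer for $m_v(c)$. This gives
$$(Pm_v)(c)+\sum_{a\ne c}(Pu)(a)\le m_v(c)+\sum_{a\ne c}u(a).$$
Since $P$ is doubly stochastic,
$$m_v(c)-(Pm_v)(c)\ge u(c)-(Pu)(c).$$
Choose $c$ maximizing $u$ within a class of size at least two. The right side is nonnegative and $P(c,c)<1$, so we delete $c$.

### 4.4 At least two sources

We find a value whose deletion can be certified constraint by constraint. Such certificates are a form of dead-end elimination, which is also used in [7].

**Tracing values back to sources.** Let $X_1$ be the set of elements reachable from sources, and let $X_0=X\setminus X_1$. The sum of $\delta$ over $X_0$ equals the total weight of moves from $X_0$ to $X_1$. Since $\delta\le0$ on $X_0$, both vanish. Thus $X_0$ is a union of isolated, doubly stochastic classes.

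Give each $c\in X$ a random *origin* $O(c)$. For $c\in X_0$, take a fixed representative of its class. For $c\in X_1$, run the following backward walk from $c$.

- At a source $b$, stop with probability $\delta(b)$, and go to $a$ with probability $P(a,b)$.
- At any other $b$, go to $a$ with probability $P(a,b)/(1-\delta(b))$.

The walk almost surely stops at a source, which is $O(c)$. In all cases, $c$ is reachable from $O(c)$.

Write $\theta(o,c)=\Pr[O(c)=o]$. The definition gives
$$\theta(o,c)-\sum_a\theta(o,a)P(a,c)=
\begin{cases}\delta(c)\,\mathbf 1_{o=c}&\text{if $c$ is a source},\\ \delta(c)\,\theta(o,c)&\text{otherwise}.\end{cases}\tag{5}$$
The left side sums to zero over $c$. For each source $a$, the numbers
$$Q(a,b)=-\delta(b)\theta(a,b)/\delta(a),\qquad \delta(b)<0,$$
therefore form a probability distribution. In particular, every source reaches an element with negative $\delta$.

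For a transversal $\bar y$, let $Z(\bar y)$ be the set of variables at which its members are pairwise distinct. It contains $v$. Fix $\bar y$ and put $Z=Z(\bar y)$. Let $x[b]$ equal $y^b$ on $Z$ and $x$ elsewhere. For a source $a$ and a feasible $x$, define
$$G_C(a,x)=\varphi_C(x)-\sum_{b:\,Q(a,b)>0}Q(a,b)\,\varphi_C(x[b])\ \in\ \mathbb Q\cup\{-\infty\}.$$

**Lemma 6.** Let $\mathcal S$ be a set of feasible assignments closed under $\mathcal C$. Suppose it contains the members of $\bar y$ and, for each source $a$, an assignment $x^a$ with $x^a_v=a$. If no transversal $\bar z$ in $\mathcal S$ has $Z(\bar z)\subsetneq Z$, then every constraint $C$ satisfies
$$\sum_{a\text{ source}}\delta(a)\,G_C(a,x^a)\ge0.$$

*Proof.* Call a transversal $\bar z$ in $\mathcal S$ *tight* if $Z(\bar z)=Z$. By hypothesis, any transversal in $\mathcal S$ with a repeat at every variable outside $Z$ is tight. For tight $\bar z$, let $[b,a]$ equal $z^b$ on $Z$ and $z^a$ elsewhere. We claim that
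$$f_a(\bar z)_v=b\quad\Longrightarrow\quad f_a(\bar z)=[b,a].\tag{6}$$
Outside $Z$, this is (R). Replacing $z^b$ by $f_a(\bar z)$ leaves a repeat at every variable outside $Z$, so the new transversal is tight. Conservativity then forces $f_a(\bar z)$ to equal $z^b$ on $Z$.

Iterating this replacement along a path shows that $[d,c]\in\mathcal S$ whenever $d$ is reachable from $c$.

Start with $\bar z=\bar y$, and process the sources in turn. For a source $a$, choose another source $c$ and an element $d$ reachable from $c$ with $\delta(d)<0$. Replace $z^d$ by $[d,c]$, and replace $z^a$ by $x^a$. Members $c$ and $d$ agree outside $Z$, so the transversal remains tight. At the end, $z^a=x^a$ for every source, and all other members have their original values on $Z$.

For this final transversal, consider the random family $([c,O(c)])_{c\in X}$. It is a transversal in $\mathcal S$. An element with negative $\delta$ is never an origin, so two members have the same origin. The family is therefore tight. By (I) and (6),
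$$\sum_c\varphi_C([c,O(c)])\ge\sum_{c}\ \sum_{b:\,P(c,b)>0}P(c,b)\,\varphi_C([b,O(c)]).$$
All terms are finite. Take expectations and apply (5). Since $[a,a]=x^a$ and $[b,a]=x^a[b]$ for sources $a$ and non-sources $b$, this gives the asserted inequality. ∎

**The algorithm.** Begin with any transversal. For every constraint $C$ and source $a$, compute
$$g_C(a)=\min\{G_C(a,x):x\text{ feasible},\ x_v=a\},$$
together with a minimizer. The function $G_C(a,x)$ depends only on the scope of $C$, so a constant number of applications of Theorem 4 suffices.

Suppose $\sum_Cw_Cg_C(a)\ge0$ for some source $a$. Then every feasible $x$ with $x_v=a$ costs at least as much as some feasible $x[b]$ with $b\ne a$. We delete $a$.

Otherwise, some constraint $C$ has $\sum_a\delta(a)g_C(a)<0$. Let $\mathcal S$ be the closure under $\mathcal C$ of $\bar y$ and the minimizers for this constraint. It has at most $|\mathcal C_{2k}|$ members. By Lemma 6, it contains a transversal with a strictly smaller set $Z$. Continue with that transversal. This happens at most $n$ times.

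All cases are now covered, and Theorem 1(a) follows. ∎

## 5. The lower bound

This is the standard duality construction of gadgets (compare [4]). Let $S$ be a free set of size $q\ge2$. We reduce from $q$-Coloring if $q\ge3$, and from 3-SAT if $q=2$. We may assume that each clause has three distinct variables.

Each constraint is a relation $R=\{t^1,\dots,t^k\}$ on $S$. The matrix with rows $t^1,\dots,t^k$ has distinct columns, and each column contains every element of $S$.

The gadget for $R$ has one variable for each $z\in D^k$, whose list is the set of entries of $z$. Its list-respecting assignments are exactly the conservative $k$-ary operations $f$. Its terminals are the columns of the matrix.

For each choice $i=(\varphi,x^1,\dots,x^k)$ of $\varphi\in\Gamma$ and finite-cost tuples, include the constraint $\varphi(f(x^1,\dots,x^k))$. For feasible $f$, put
$$M(i,f)=\varphi(f(x^1,\dots,x^k))-\frac1k\sum_j\varphi(x^j).$$
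Every vector $\omega\ge0$ with $M\omega\le0$ is supported on $\mathcal C_k$. By linear programming duality, there are integers $\lambda_i\ge0$ such that $\sum_i\lambda_iM(i,f)$ is nonnegative for all feasible $f$, and at least $1$ for $f\notin\mathcal C_k$. It vanishes on each projection, because its sum over the projections is zero.

Give constraint $i$ weight $N\lambda_i+1$, and replace each constraint of the input by its gadget. Choose $N$ larger than the total possible variation of the added unit-weight terms. This variation is linear in the input size.

A satisfying assignment extends by using a projection in every gadget. Conversely, a member of $\mathcal C_k$ is a projection on $S$, so it assigns a tuple of $R$ to the terminals. If the input is unsatisfiable, some gadget must therefore use an operation outside $\mathcal C_k$, which adds at least $N$ to the main term of the cost.

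The optimum thus decides the input. The reduction increases pathwidth by only a constant, proving Theorem 1(b). ∎

## 6. Graph homomorphisms without lists

We repeatedly use the fact that no vertex of a core has its neighborhood contained in that of another vertex.

### 6.1 Proof of Theorem 2(a)

We need a simple form of the absorption loop lemmas of Barto and Kozik (compare [1]).

**Lemma 7.** Let $e$ be an idempotent binary operation on a finite set $A$, and let $\Delta=\{(a,a):a\in A\}$. Suppose a nonempty $R\subseteq A^2$ contains $e(R,R)$, $e(R,\Delta)$ and $e(\Delta,R)$. Then $R$ meets $\Delta$.

*Proof.* Use induction on $|A|$, regarding $R$ as a digraph. Every arc $(a,b)$ gives a walk $a,e(a,b),b$. Thus nontrivial walks can be lengthened by one, and $R$ has a cycle.

Each strong component is closed under $e$: apply $e(a,\cdot)$ to walks between $a$ and $b$. We may therefore assume that $R$ is strongly connected and $|A|\ge2$.

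Let $A_j$ be the set of endpoints of walks of length $j$ from a fixed vertex. Each $A_j$ is closed under $e$, and $A_j=A$ for large $j$. Choose $j$ with $A_j\ne A=A_{j+1}$. Then $R\cap A_j^2$ is nonempty, and induction applies to $A_j$. ∎

If $H$ is not a core or is disconnected, use its core or its components. Otherwise, $H$ is a connected non-bipartite core. Larose and Tardif [11] showed that a connected non-projective graph on at least three vertices has an idempotent homomorphism $e:H^2\to H$ that is not a projection.

We claim that no map $e(\cdot,b)$ or $e(b,\cdot)$ is bijective. Suppose $g=e(\cdot,b)$ is bijective, and let $g'=e(\cdot,b')$ for a neighbor $b'$ of $b$. The pair $(g,g')$ maps ordered edges to ordered edges. Choose $m\ge1$ with $g^m=\mathrm{id}$. Then $N(x)\subseteq N((g')^m(x))$ for every $x$, so $(g')^m=\mathrm{id}$.

Thus $g'$ is bijective, and $N(g'(x))=g(N(x))$ shows that $g$ determines $g'$. Any two vertices of $H$ are joined by an even walk. Hence all maps $e(\cdot,b)$ coincide, and $e$ is the first projection, a contradiction. The other side is symmetric.

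Let $G$ be the input graph. Maintain a set $U$ of vertices for which one value has been proved impossible. Find a homomorphism from $G[U]$ avoiding these values in time $O^*((h-1)^t)$, or reject.

Split each vertex outside $U$ into copies of degree one. The homomorphism extends to the split graph. Now merge the copies back, one at a time into a main copy, without requiring the excluded values to be avoided. The intermediate graphs have width at most $\max(t,1)$.

To merge $x$ and $x'$, maintain a nonempty set $R$ of value pairs at $(x,x')$, with one homomorphism realizing each pair. Close $R$ under $e$ by combining these homomorphisms.

For each stored homomorphism $y$ and each $a\in V(H)$, search the box $\prod_w e(V(H),y_w)$ for a homomorphism taking the values $e(a,y_x)$ and $e(a,y_{x'})$ at $x$ and $x'$. Make the corresponding search with the arguments of $e$ exchanged, and add the results to $R$. By the claim, every side of these boxes has size at most $h-1$.

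If a search fails, no homomorphism $s:G\to H$ gives the original of $x$ the value $a$, since $e(s,y)$ or $e(y,s)$ would have qualified. Add this vertex to $U$ and restart. If no search fails, $R$ eventually satisfies Lemma 7, which gives a homomorphism agreeing on $x$ and $x'$. There are polynomially many searches in total. ∎

### 6.2 Proof of Theorem 2(b)

We start with a graph that stays rigid even when a map may break some edges.

**Lemma 8.** There are an $n$-vertex graph $G$, with no 4-cycle and minimum degree at least two, and a vertex $z$ with the following properties. The graph $G_0=G-z$ is connected and non-bipartite. Moreover, suppose $g:V(G_0)\to V(G)$ moves some vertex, and every moved vertex has at most one unmoved neighbor in $G_0$. Then $g$ sends more than $n$ edges to non-edges.

*Proof.* Take the random graph $G(n,p)$ with $p=n^{-0.9}$. Put $d=np$, $\ell=\ln n$ and $m_0=100\ell/p$. With high probability:

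1. All degrees are at least $0.9d$, and the 4-cycles are pairwise vertex-disjoint.
2. Every set of $m$ vertices spans at most $pm^2+2m\ell$ edges.
3. Every set of $m\ge m_0$ vertices spans at least $pm^2/8$ edges. Any two disjoint sets of size at least $n/5$ are joined by more than $n$ edges.
4. For every set $W$ of at least $n/\ell^2$ vertices, every injection from $W$ into its complement sends at most half of the edges inside $W$ to edges.

The expected number of intersecting pairs of 4-cycles is $O(d^8/n)=o(1)$. The rest of statements 1–3 follows from Chernoff bounds and a union bound.

For statement 4, expose the edges inside $W$. We may assume there are $E\ge n^{1.1}/(8\ell^4)$ of them. Their images are distinct, unexposed pairs. The failure probability is at most $2^Ep^{E/2}$, and there are at most $(n+1)^n$ choices of set and injection.

Delete one edge from each 4-cycle to obtain $G$, and choose any $z$. The deleted edges form a matching. By statement 2, every nonempty subgraph of minimum degree at least $d/2$ has at least $n/5$ vertices. Statement 3 now shows that $G_0$ is connected and non-bipartite.

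Suppose $g$ is a counterexample, and let $U$ be its set of moved vertices. The same minimum-degree argument gives $|U|\ge n/5$. In the original random graph, at most $2n$ edges inside $U$ are sent to non-edges.

Put $m=|g(U)|$. By statement 2, $g(U)$ has a proper coloring with at most $2pm+4\ell+1$ colors. Pull it back to $U$. At most $2n$ edges are monochromatic. By statement 3, color classes of size at least $m_0$ cover only $O(n/\ell)$ vertices. Therefore
$$(2pm+4\ell+1)m_0\ge n/6,$$
and $m=\Omega(n/\ell)$.

Choose one preimage in $U$ of each element of $g(U)$. On this set, $g$ is injective and has no fixed point. It therefore has a subset $W$ of size at least $m/3$ with $g(W)\cap W=\emptyset$. By statements 3 and 4, at least $p|W|^2/16>2n$ edges inside $W$ are sent to non-edges, a contradiction. ∎

**The construction.** For a nonempty word $u$ over $V(G)$, define $[u]=v$ if all its letters equal $v$. Otherwise, define $[u]=\langle v,a\rangle$, where $v$ is the first letter and $a$ is the first letter different from $v$. Call these elements *plain* and *marked*, respectively.

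Let $S$ be the graph on these elements in which $[u]$ and $[u']$ are adjacent whenever $u,u'$ have equal length and are adjacent letter by letter. The plain vertices induce $G$. Taking the first letter is a homomorphism $S\to G$, so $S$ is loopless.

Concatenation gives a well-defined idempotent multiplication $[u]\cdot[u']=[uu']$. It is a homomorphism $S^2\to S$. We record three facts.

**(S1)** *Two distinct plain vertices have at most one common neighbor, and it is plain.* Every letter of a neighbor of a plain vertex $v$ is adjacent to $v$, and $G$ has no 4-cycle.

**(S2)** *Every marked neighbor $\langle v',a'\rangle$ of a plain vertex $v$ is adjacent to every $\langle v,a\rangle$.* Use the words $vva$ and $v'a'b$, where $b$ is a neighbor of $a$.

**(S3)** *The only homomorphism $G_0\to S$ is the inclusion.*

To prove (S3), first take first letters. This gives a homomorphism $G_0\to G$. Each moved vertex has at most one unmoved neighbor, because $G$ has no 4-cycle. By Lemma 8, no vertex moves.

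Now let $g(v)=a$ if $v$ is sent to $\langle v,a\rangle$, and let $g(v)=v$ otherwise. Consider an edge $vv'$ with a moved endpoint. In two words witnessing the adjacency of its images, inspect the first position where either word changes letter. One of the following holds:

- $v$ is moved and $g(v)\sim v'$;
- $v'$ is moved and $v\sim g(v')$;
- both are moved and $g(v)\sim g(v')$.

A moved vertex $v$ has at most one neighbor adjacent to $g(v)$. Hence it has at most one unmoved neighbor, and $g$ breaks at most $n$ edges. Lemma 8 proves (S3).

Let $S'$ be the component containing $G_0$ after the plain vertex $z$ is deleted from $S$. Let $\rho$ retract $S'$ onto its core $H$. By (S3), $H$ contains $G_0$. It is connected and non-bipartite.

**$H$ is not projective.** A product equals $z$ only if both factors equal $z$. Also, $S'\times S'$ is connected. Thus $S'$ is closed under multiplication, and $e(x,y)=\rho(x\cdot y)$ is an idempotent homomorphism $H^2\to H$.

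Choose distinct neighbors $v,v'$ of $z$ in $G$, and an edge $yy'$ of $G_0$. The marked vertex $z\cdot y'$ is adjacent to both $v\cdot y$ and $v'\cdot y$. Hence $e(v,y)$ and $e(v',y)$ have a common neighbor in $H$. By (S1), $v$ and $v'$ have none. So $e$ is not the first projection. Using $y'\cdot z$ shows that it is not the second.

**$H$ is indecomposable.** Suppose $H=H_1\times H_2$, with at least two vertices in each factor. Both factors are connected and non-bipartite, and neither has two distinct vertices with nested neighborhoods. They therefore have minimum degree at least two.

It follows that distinct vertices $(s,u)$ and $(s',u)$ with a common neighbor have at least two common neighbors. By (S1),
$$\text{such a pair cannot consist of two plain vertices.}\tag{7}$$
Such pairs exist, so $H$ has a marked vertex. A vertex $\langle z,a\rangle$ has at most one plain neighbor, and no neighbor with first letter $z$. Hence $H$ has a marked vertex $x'=\langle x,a\rangle$ with $x\in V(G_0)$.

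Write $x=(x_1,x_2)$ and $x'=(x'_1,x'_2)$ in product coordinates. By symmetry, assume $x_2\ne x'_2$. Choose $u\in N(x_2)\setminus N(x'_2)$ and distinct $s,s'\in N(x_1)$. Both $(s,u)$ and $(s',u)$ are adjacent to $x$ but not to $x'$. By (S2), both are plain, contradicting (7). ∎

### 6.3 Proof of Theorem 3

We may assume that $H$ is a core. Dynamic programming with the states $V(H)\cup\{\times\}$, where $\times$ means deleted, gives the upper bound.

**A selector.** Let $K$ be a maximum clique of $H$. Take copies $H_1,\dots,H_k$ of $H$, pairwise completely joined, and let $K_i$ be the copy of $K$ in $H_i$. For each $c\in K_1\times\dots\times K_k$, add a *guard* adjacent to $K_i\setminus\{c_i\}$ for every $i$.

Give the guards weight $W^2$, the vertices of the cliques $K_i$ weight $W$, and the other vertices weight $1$, for a sufficiently large constant $W$. Implement weights by nonadjacent twins. An optimal solution keeps all or none of each twin class.

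Keeping all guards and one $H_i$ is feasible: send guard $c$ to the vertex of $K$ corresponding to $c_i$. Every optimum therefore keeps all guards and at least $|K|$ vertices of the clique $\bigcup_iK_i$.

If it deleted a vertex $c_i$ from every $K_i$, guard $c$ would extend the kept vertices to a clique larger than $K$. So some $K_i$ is kept entirely, which excludes every vertex of the other copies. Thus the optima keep exactly the guards and one $H_i$.

Given words $t^1,\dots,t^k$ of equal length over $V(H)\cup\{\times\}$, add a terminal for each position $j$. Join it in $H_i$ to the neighborhood of $t^i_j$, or to all of $H_i$ if $t^i_j=\times$.

Each word $t^i$ can be realized at minimum internal cost. Conversely, at minimum internal cost, one representative from each twin class of some $H_i$ is mapped by an automorphism $\sigma$ of $H$. The terminals must then spell $\sigma(t^i)$, possibly with additional deletions.

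**The reduction.** For a length $m$, choose the most common number $j$ of occurrences of $\times$ in words of that length. Among these words, choose one codeword from each orbit of $\mathrm{Aut}(H)$. The number of codewords satisfies
$$B\ge\frac{(h+1)^m}{(m+1)\,h!}.$$
Fix $m$ so large that $B\ge3$ and $(h+1-\varepsilon)^m\le B-1$.

Take an $n$-vertex instance of $B$-Coloring with no isolated vertices and a path decomposition of width $t$. Replace each vertex by a block of $m$ terminals. For each edge, attach $mn+1$ copies of the selector for all ordered pairs of distinct codewords. Set the budget to $jn$ plus the sum of the minimum internal costs.

A proper coloring gives a solution within budget. Conversely, a solution within budget has, for every edge, a selector at minimum cost. Every block then contains at least $j$ deletions, and hence exactly $j$. Each block spells an automorphic image of a codeword, and adjacent blocks lie in different orbits. This gives a proper $B$-coloring.

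The new pathwidth is $mt+O(1)$. An algorithm with base $h+1-\varepsilon$ would therefore solve $B$-Coloring in time $O^*((B-1)^t)$, contradicting pw-SETH. ∎
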